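# MOTT'S FORMULA FOR THE ONE-DIMENSIONAL SCHRÖDINGER OPERATOR WITH WHITE-NOISE POTENTIAL

Claude

*Autonomous unpublished manuscript*

We consider the Schrödinger operator on $\mathbb R$ whose potential is Gaussian white noise. Mott predicted in 1968 that the ac-conductivity of a localized system in one dimension vanishes like $\omega^2\log^2\omega$ at small frequency $\omega$. We prove this, with the exact constant, at every Fermi energy. The conductivity is governed by two Riccati diffusions driven by the same Brownian motion. We find their joint stationary distribution by adapting the multiline process of Ferrari and Martin, with a Darboux transformation in the role of the queue. The distribution is that of the Stieltjes transform of a gamma process.

**1. Introduction.** Let $B$ be a two-sided standard Brownian motion, and let

$$H=-\frac{d^2}{dx^2}+B'(x)\qquad\text{on }L^2(\mathbb R).$$

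Other noise strengths reduce to this one by scaling. With probability 1, $H$ is self-adjoint and has an orthonormal basis of real, exponentially decaying eigenfunctions $\varphi_j$, with simple eigenvalues $E_j$ [6, 16]. We write $\gamma(E)$ for the Lyapunov exponent, $N(E)$ for the integrated density of states, and $n=N'$.

Fill all states up to a Fermi energy $E_F$, and apply a weak electric field of frequency $\omega>0$. The dissipative response is described by the Kubo *conductivity measure*

$$\Sigma(d\omega)=\pi\,\mathbb E\sum_{E_j\le E_F<E_k}\varphi_j(0)^2\,(E_k-E_j)\,\langle\varphi_j,x\varphi_k\rangle^2\,\delta_{E_k-E_j}(d\omega).\tag{1.1}$$

This is the definition used in [14], written in the eigenbasis. The factor $\varphi_j(0)^2$ turns the sum into a sum per unit length. The density $\sigma(\omega)$ of $\Sigma$ is the *ac-conductivity*.

Mott [17] argued that the main contribution at small $\omega$ comes from pairs of resonating wells at distance about $\gamma^{-1}\log(1/\omega)$. In dimension $d$ this predicts that $\sigma(\omega)$ is of order $\omega^2\log^{d+1}(1/\omega)$. Berezinskii [1] obtained the one-dimensional law by summing diagrams in the limit of weak disorder. Further nonrigorous derivations are given in [9, 13, 15].

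The main rigorous result is due to Klein, Lenoble and Müller [14]. For the lattice Anderson model in the localized regime, they showed that the average of the conductivity over $[0,\omega]$ is $O(\omega^2\log^{d+2}(1/\omega))$. This has one more logarithm than predicted. To our knowledge, neither the predicted upper bound nor a matching lower bound has been proved for any random Schrödinger operator.

We will show that, for the operator $H$ and every $E_F\in\mathbb R$,

$$\sigma(\omega)\sim\frac{\pi}{2}\,\frac{n(E_F)^2}{\gamma(E_F)^3}\;\omega^2\log^2\frac1\omega\qquad\text{as }\omega\downarrow0.\tag{1.2}$$

The constant is the one given by Mott's argument. Our method is specific to white noise in one dimension, and does not settle the lattice model or the case $d\ge2$.

The difficulty is that (1.1) involves two energies. At one energy, the logarithmic derivative of a solution of $H\psi=E\psi$ is a diffusion, whose stationary law was found by Frisch and Lloyd [11] and Halperin [12]. At two energies one needs the *joint* stationary law of two such diffusions, driven by the same noise.

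Ferrari and Martin [10] solved a problem of this kind for exclusion processes coupled by common clocks. They introduced a *multiline process*, in which each line follows the one-line dynamics and passes a modified noise on to the next line. A product measure is invariant for the lines, and a queueing map carries the multiline dynamics to the coupled dynamics. The same scheme has since been used for polymers and the KPZ equation; see [4] and the references there.

We apply it with the Darboux transformation [5] in place of the queue. The lines again have an invariant product weight, but this weight has infinite mass. We therefore use it to separate variables in the stationarity equation, and then find the solution which is a probability distribution. The answer is expressed through a gamma process. Gamma spectral weights are familiar from the tridiagonal $\beta$-ensembles [7], and there are related results for random Jacobi matrices at high temperature [8, 18].

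Section 2 collects known facts about one energy and states the results. The multiline process is studied in Section 3, and the stationary distribution is identified in Section 4. In Section 5 we estimate its density. Section 6 expresses the conductivity in terms of this density, and Section 7 proves (1.2).

## 2. Main results.

2.1. *One energy.* The equation $H\psi=E\psi$ means $d\psi=\psi'\,dx$, $d\psi'=-E\psi\,dx+\psi\,dB$. Write $\vec\psi=(\psi,\psi')$, and let $\Phi_E(x)\in SL_2$ be the matrix taking $\vec\psi(0)$ to $\vec\psi(x)$. The law of the noise is invariant under translation and under the reflection $x\mapsto-x$. Constants $C,c>0$ are uniform for energies in a compact set.

We use the following standard facts. The first two come from the theory of random matrix products [2, 3]; for the explicit formulas see [11, 12, 15].

(a) The function $\gamma$ is positive and continuous on $\mathbb R$. The supremum of $\|\Phi_E\|$ over a bounded interval has all moments. As $x\to\infty$, for some $p\in(0,1)$,

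$$\sup_{|v|=1}\mathbb E\big(\log|\Phi_E(x)v|-\gamma(E)x\big)^2=o(x^2),\qquad \sup_{|v|=1}\mathbb E|\Phi_E(x)v|^{-p}\le Ce^{-cx}.\tag{2.1}$$

By reflection the same holds for $\Phi_E(x)^{-1}$.

(b) For fixed $E$ there is almost surely a solution $\psi_E$, unique up to a constant, which decays exponentially at $-\infty$. The process $Z_E=\psi_E'/\psi_E$ is stationary, is adapted to the past of the noise, and solves

$$dZ_E=-(E+Z_E^2)\,dx+dB.\tag{2.2}$$

For real $E$ it is a diffusion on the circle $\mathbb R\cup\{\infty\}$, and $Z_E(0)$ has a density bounded by $C/(1+z^2)$.

(c) The function $N$ is smooth, positive and increasing. It is integrable at $-\infty$ and is $O(\sqrt E)$ at $+\infty$. There is a real constant $c_0$ such that

$$\Omega(E)=c_0-\int\Big(\frac1{e-E}-\frac e{1+e^2}\Big)N(e)\,de,\qquad E\notin\mathbb R,$$

has boundary values $\Omega(E\pm i0)=\gamma(E)\mp i\pi N(E)$ and satisfies

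$$\Omega'=2(E+\Omega^2).\tag{2.3}$$

Taking imaginary parts in (2.3) gives $n=4\gamma N$.

2.2. *Two energies.* Let $(e_k,g_k)$ be the points of a Poisson process on $\mathbb R\times(0,\infty)$ with intensity

$$2N(e)\,de\;g^{-1}e^{-2g}\,dg.\tag{2.4}$$

Thus $\sum_kg_k\delta_{e_k}$ is a gamma process with mean $N(e)\,de$. Define

$$\mathcal Z(E)=c_0-\lim_{R\to\infty}\bigg(\sum_{|e_k|\le R}\frac{g_k}{e_k-E}-\int_{-R}^R\frac{eN(e)}{1+e^2}\,de\bigg).\tag{2.5}$$

For each fixed $E\in\mathbb C$ the limit exists almost surely. Indeed, the sum over bounded $e_k$ converges absolutely, and the centered sum over large $e_k$ converges in $L^2$. For the same reasons, $\mathcal Z(E\pm i\varepsilon)\to\mathcal Z(E)$ in probability when $E$ is real.

THEOREM 2.1. *For real $E_1\ne E_2$, the pair $(Z_{E_1}(0),Z_{E_2}(0))$ has the same distribution as $(\mathcal Z(E_1),\mathcal Z(E_2))$.*

2.3. *The conductivity.* Define a measure on $\{E_1\neq E_2\}$ by

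$$\mathcal D=\mathbb E\sum_{j\ne k}\varphi_j(0)^2\langle\varphi_j,x\varphi_k\rangle^2\,\delta_{(E_j,E_k)}.$$

THEOREM 2.2. *The measure $\mathcal D$ has a density $D(E_1,E_2)$. For every $E\in\mathbb R$, as $E_1,E_2\to E$ with $E_1<E_2$,*

$$D(E_1,E_2)\sim\frac{n(E)^2}{2\gamma(E)^3}\,\log^2\frac1{E_2-E_1}.$$

By (1.1), $\Sigma$ then has density $\sigma(\omega)=\pi\omega\int_{E_F-\omega}^{E_F}D(E,E+\omega)\,dE$. So Theorem 2.2 implies (1.2).

Throughout we write $\omega=E_2-E_1$.

**3. Multiline process.** The pair $(Z_{E_1},Z_{E_2})$ has generator

$$\mathcal L=\tfrac12(\partial_1+\partial_2)^2-(E_1+z_1^2)\partial_1-(E_2+z_2^2)\partial_2 .$$

For $t=(t_1,t_2)$ and $\tau=t_1+t_2$ we have $\mathcal Le^{2t\cdot z}=\mathcal Pe^{2t\cdot z}$, where

$$\mathcal P=2\tau^2-\sum_{l=1}^2t_l\big(2E_l+\tfrac12\partial_{t_l}^2\big)$$

acts on $t$. So $\mathcal P\phi=0$ is the stationarity equation for a Laplace transform $\phi$.

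Let $\mu_1(t),\mu_2(t)$ be the roots of

$$1+\frac{t_1}{\mu-E_1}+\frac{t_2}{\mu-E_2}=0.\tag{3.1}$$

For small $t$ we have $\mu_l=E_l-t_l+O(|t|^2)$, so the roots serve as local coordinates.

PROPOSITION 3.1. *Let $E_1\ne E_2$ be complex, and let $A_l$ solve $A_l''(\mu)=-4\mu A_l(\mu)$ near $E_l$. Then $\mathcal P[A_1(\mu_1)A_2(\mu_2)]=0$ for small $t$.*

To prove this we first take real energies, and define a process with two lines $\zeta_1,\zeta_2$. Each line follows the dynamics (2.2). The first line is driven by $B$, and the second by a noise which the first has modified:

$$d\zeta_1=-(E_1+\zeta_1^2)\,dx+dB,\qquad d\zeta_2=-(E_2+\zeta_2^2)\,dx+d(B-2\zeta_1).\tag{3.2}$$

Put $w=\zeta_1+\zeta_2$ and $v=\zeta_1-\zeta_2$. The *output* of the two lines is

$$z_1=\zeta_1,\qquad z_2=\zeta_1-\omega/w.\tag{3.3}$$

LEMMA 3.2. (i) *As long as the lines are finite and $w\neq0$, the output is a diffusion with generator $\mathcal L$.*

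(ii) *Let $\rho_E(\zeta)=\exp(-2E\zeta-\frac23\zeta^3)$. The product weight $\rho=\rho_{E_1}(\zeta_1)\rho_{E_2}(\zeta_2)$ is annihilated by the adjoint of the generator of* (3.2).

PROOF. Adding the equations (3.2) gives $dw=(wv-\omega)\,dx$. Hence

$$dz_2=d\zeta_1+\frac{\omega(wv-\omega)}{w^2}\,dx=-(E_2+z_2^2)\,dx+dB,$$

which is (i).

For (ii), put $b_l=-(E_l+\zeta_l^2)=\frac12\partial_{\zeta_l}\log\rho$ and $X=\partial_{\zeta_1}-\partial_{\zeta_2}$. The generator is

$$\big[\tfrac12X^2+(b_1-b_2)X\big]+\big[b_2\partial_{\zeta_1}-b_1\partial_{\zeta_2}\big].$$

The first bracket is $(2\rho)^{-1}X\rho X$, which is symmetric with respect to $\rho$. The second is a divergence-free vector field which annihilates $\rho$. □

PROOF OF PROPOSITION 3.1. In the coordinates $w,v$,

$$\log\rho=-(E_1+E_2)w+\omega v-\tfrac16w^3-\tfrac12wv^2,\qquad 2t\cdot z=\tau(w+v)-2t_2\omega/w .$$

For $w>0$, Gaussian integration gives

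$$k(w):=\int e^{2t\cdot z}\rho\,dv=\sqrt{2\pi/w}\,\exp\Big(-aw-\frac{w^3}6+\frac b{2w}\Big),$$

where $a=E_1+E_2-\tau$ and $b=(\omega+\tau)^2-4t_2\omega$. From (3.1), $a=\mu_1+\mu_2$ and $b=(\mu_1-\mu_2)^2$. Comparing with the case $t=0$, we see that

$$k(w)=\int\rho_{\mu_1}(\zeta_1)\rho_{\mu_2}(\zeta_2)\,dv .\tag{3.4}$$

Thus tilting the output has the same effect on $w$ as changing the parameters of the two independent lines.

We obtain two equations for $k$. First apply Lemma 3.2 to $\chi(w)e^{2t\cdot z}$, with $\chi\in C_c^\infty(0,\infty)$. Under the tilted weight the mean of $wv-\omega$ is $\tau$. Hence $\int(\chi\,\mathcal Pk+\chi'\tau k)\,dw=0$, that is,

$$\mathcal Pk=\tau\,\partial_wk.$$

Next let $\mathcal A_l=\partial_{\mu_l}^2+4\mu_l$. Since $(\partial_\mu^2+4\mu)\rho_\mu=-2\partial_\zeta\rho_\mu$, (3.4) gives

$$\mathcal A_1k=\mathcal A_2k=-2\partial_wk.$$

Both equations extend to complex $E_l$ and $t$ by analyticity.

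So $\mathcal P+\frac\tau2\mathcal A_1$ and $\mathcal A_1-\mathcal A_2$ annihilate $k(w)$ for every $w>0$. Use $(a,b)$ as local coordinates. Then $\partial_a^i\partial_b^jk=(-w)^i(2w)^{-j}k$, so the only operators of order at most 2 which annihilate every $k(w)$ are the multiples of $\partial_a\partial_b+\frac12$ by a function. Therefore $\mathcal P+\frac\tau2\mathcal A_1$ is a multiple of $\mathcal A_1-\mathcal A_2$ by a function. Both $\mathcal A_l$ annihilate $A_1(\mu_1)A_2(\mu_2)$, and hence so does $\mathcal P$. □

## 4. Realization of the stationary distribution by the gamma process.

PROOF OF THEOREM 2.1. We start with nonreal $E_1\neq E_2$, and write $\mathcal Z=(\mathcal Z(E_1),\mathcal Z(E_2))$. This vector has exponential moments. In each half-plane define $A$ by $A'/A=-2\Omega$. By (2.3), $A''(\mu)=-4\mu A(\mu)$.

From (3.1),

$$1+\sum_l\frac{t_l}{e-E_l}=\prod_l\frac{e-\mu_l}{e-E_l},\qquad\sum_l(\mu_l-E_l)=-\tau.$$

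For small $t$, the exponential formula for the Poisson process (2.4) therefore gives

$$\log\mathbb Ee^{2t\cdot\mathcal Z}=2c_0\tau+2\int\Big(\frac{\tau e}{1+e^2}-\sum_l\log\frac{e-\mu_l}{e-E_l}\Big)N(e)\,de=\sum_l\log\frac{A(\mu_l)}{A(E_l)}.$$

By Proposition 3.1, for small $t$,

$$\mathbb E\big[(\mathcal Le^{2t\cdot z})(\mathcal Z)\big]=0.\tag{4.1}$$

The sign of $\operatorname{Im}\mathcal Z(E_l)$ is opposite to that of $\operatorname{Im}E_l$. So $e^{2t_l\mathcal Z(E_l)}$ is bounded on a half-line of imaginary $t_l$. The left-hand side of (4.1) is holomorphic near the product of these two half-lines, and hence vanishes there.

Now let $E_1\neq E_2$ be real. Let $h(z)=h_1(z_1)h_2(z_2)$, where each $h_l$ is $(z-i)^{-m}$ or $(z+i)^{-m}$ for some $m\ge0$. Move $E_l$ to $E_l\pm i\varepsilon$, choosing the sign so that $\mathcal Z(E_l\pm i\varepsilon)$ lies in the half-plane without the pole of $h_l$. For $m\geq 1$,

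$$(1\pm iz)^{-m}=\frac1{(m-1)!}\int_0^\infty s^{m-1}e^{-s}e^{\mp isz}\,ds .$$

Integrating (4.1) thus gives $\mathbb E\,\mathcal Lh(\mathcal Z)=0$ at the perturbed energies. The function $\mathcal Lh$ is bounded and continuous on the product of the closed half-planes, so we may let $\varepsilon\to0$.

These functions $h$ span the trigonometric polynomials on the torus $(\mathbb R\cup\{\infty\})^2$, on which $\mathcal L$ has smooth coefficients. Hence the law of $\mathcal Z$ is stationary for $\mathcal L$.

Finally, the stationary law is unique. For unit vectors $v,v'$, the sine of the angle between $\Phi_E(x)v$ and $\Phi_E(x)v'$ is at most $|\Phi_E(x)v|^{-1}|\Phi_E(x)v'|^{-1}$. By (2.1) this tends to 0 in probability. So two copies of the pair process, driven by the same noise, approach each other in each coordinate. □

**5. Estimates for the stationary density.** From now on $E_1<E_2$. For $z\in\mathbb R^2$ put

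$$y=y(z)=\frac{z_1-z_2}{\omega}.$$

In this section $Z=(\mathcal Z(E_1),\mathcal Z(E_2))$. A Poisson point $(e,g)$ contributes to $Z$ the *jump*

$$z=\Big(\frac{-g}{e-E_1},\frac{-g}{e-E_2}\Big),\qquad\text{for which}\quad y(z)=\frac g{\Delta(e)},\quad \Delta(e)=(e-E_1)(e-E_2).$$

The inverse map is $g=z_1z_2/y$, $e=E_1-g/z_1$, and $de\,dg=g\,dz/(\omega y^2)$. So the jumps have intensity

$$\nu(z)=\frac{2N(e)e^{-2g}}{\omega y^2}\,\mathbf 1_{\{g>0\}}\le\frac{C(1+|z_1|^{-1/2})}{\omega y^2}\,\mathbf 1_{\{g>0\}}.\tag{5.1}$$

Let $y_k$ be the values of $y$ at the jumps, so that $y(Z)=\sum y_k$. Put $J=\max|y_k|$ and $S=\sum|y_k|$. Applying Mecke's formula to the largest jump shows that $Z$ has the density

$$f(z)=\mathbb E\big[\nu(z-Z)\,\mathbf 1_{\{|y(z-Z)|>J\}}\big].\tag{5.2}$$

We write $\check f(z)=f(-z)$.

LEMMA 5.1. (i) $(1+y^2)f(z)\le C/\omega$ *for all $z$.*

(ii) *If $z_1>0>z_2$, then $y^2f(z)\le C\omega^{-1}\min(z_1,-z_2)^{-1/6}$.*

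(iii) *If $E_1,E_2\to E$, while $z$ stays bounded, $y\to+\infty$ and $\omega y\to0$, then $\omega y^2f(z)\to2N(E)$.*

PROOF. The set $\{|\Delta|<1/s\}$ has length at most $Cs^{-1/2}$, and $N\le C(1+s^{-1/4})$ on it. Hence

$$\int_{|y|<t}|y|\,\nu\,dz\le\int N(e)\min\big(|\Delta(e)|^{-1},2t\big)\,de\le C(t^{1/2}+t^{1/4}).\tag{5.3}$$

Considering only points with $g\in[1,2]$ and $e>E_2+1$, we find that $\mathbb P(\max y_k<t)\le\exp(-ct^{-1/2})$ for small $t$. So all negative moments of $J$ are bounded.

Given $J=t$, the other jumps form a Poisson process restricted to $\{|y|<t\}$. By (5.3), the conditional $m$th moment of $S/J$ is at most $C_m(1+t^{-3/4})^m$. Thus all moments of

$$\Theta=1+(1+S)/J$$

are bounded. Summing (5.3) over dyadic scales gives $\mathbb P(J>t)\le Ct^{-1/2}$ for $t\ge1$. So $J$ and $S$ are tight.

On the event in (5.2) we have $1+|y(z)|\le\Theta\,|y(z-Z)|$. By (5.1),

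$$\omega(1+y^2)f(z)\le C\,\mathbb E\big[\Theta^2(1+|z_1-Z_1|^{-1/2})\mathbf 1_{\{g(z-Z)>0\}}\big]\le C\,\mathbb P(g(z-Z)>0)^{1/6}.$$

In the last step we used Hölder's inequality with exponents $6,\frac32,6$, and the bounded density of $Z_1$. This gives (i).

No jump has positive first coordinate and negative second coordinate. So in case (ii), $g(z-Z)>0$ forces $Z_1\ge z_1$ or $Z_2\le z_2$. This has probability at most $C/\min(z_1,-z_2)$.

In case (iii), tightness gives $y(z-Z)/y(z)\to1$ and $y(z-Z)/J\to\infty$ in probability. The two coordinates of $z-Z$ differ by $o(1)$, and are bounded away from $0$ and $\infty$ in probability. So with probability tending to 1, $g(z-Z)$ is positive and small, and $e(z-Z)$ is close to $E$. Hence the integrand of (5.2), multiplied by $\omega y^2$, tends to $2N(E)$ in probability. It is bounded in $L^{6/5}$ by the estimate above, and (iii) follows. □

Write $z_l=\cot\theta_l$, and define

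$$\eta(z)=\frac{|y|}{\sqrt{(1+z_1^2)(1+z_2^2)}}=\frac{|\sin(\theta_1-\theta_2)|}{\omega},\qquad s(z)=\operatorname{sgn}\big(y\,(1+z_1z_2)\big).$$

Let $S_\pm=\{s=\pm1\}$. The map $z\mapsto-z$ preserves $\eta$ and exchanges $S_+$ with $S_-$. Since $dz/(z_1-z_2)^2=d\theta/\sin^2(\theta_1-\theta_2)$, Lemma 5.1(i) gives

$$\mathbb P(\eta(Z)>t)\le C/t.\tag{5.4}$$

The measure which will describe a pair of eigenfunctions is

$$q(dz)=y^2f(z)\check f(z)\,dz.$$

In the rest of the paper $\ell=\log(1/\omega)$. Limits are taken as $E_1,E_2\to E$, and $N,\gamma$ stand for $N(E),\gamma(E)$. Note that $\log^+\eta\le\ell$.

LEMMA 5.2. *For each $u\in[0,1]$,*

$$\mathbb P(Z\in S_-,\ \log^+\eta\le u\ell)=(2Nu+o(1))\,\omega\ell,\tag{5.5}$$

$$q(S_\pm\cap\{\log^+\eta\le u\ell\})=(4N^2u+o(1))\,\ell.\tag{5.6}$$

PROOF. Write $Z=Z^o+Z^i$, where $Z^i$ is the sum of the jumps with $e\in(E_1,E_2)$. The two parts are independent. Put $Y^+=y(Z^o)$ and $Y^-=-y(Z^i)$. Both are positive, and

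$$-\omega Y^-\le Z_1^i\le0\le Z^i_2\le\omega Y^-.$$

By the previous proof, $Z^o$, $Y^+$ and $1/Y^+$ are tight, and $\mathbb E\log^+(1/Y^+)\le C$.

The mean number of terms of $Y^-$ which exceed $t$ is

$$\lambda(t)=\int_{E_1}^{E_2}2N(e)\int_{t|\Delta(e)|}^\infty g^{-1}e^{-2g}\,dg\,de .$$

For $t\le\omega^{-2}$ this is $(2N+o(1))\,\omega\,[\log(1/(t\omega^2))+O(1)]$. The remaining terms have expected sum at most $C\omega t$. Hence $1-e^{-\lambda(t)}\le\mathbb P(Y^->t)\le\lambda(t)+C\omega$. It follows that, for fixed $a>0$ and $u\in[0,1]$,

$$\mathbb P(Y^->a\omega^{-u})=(2N(2-u)+o(1))\,\omega\ell,\tag{5.7}$$

and that $\mathbb P(Y^->t)\le C\omega(\ell+\log^+(1/t))$ for all $t>0$.

For $m\ge1$ let $O_m=\{|Z^o|\le m,\ 1/m\le Y^+\le m\}$. We discard three parts of the event $\{Z\in S_-\}$.

*Case* 1. $y>0$. Then $Z_1>0>Z_2$ and $|Z_1Z_2|>1$. By Lemma 5.1(ii) this has probability at most

$$C\omega\iint_{a\ge b>0,\ ab>1}b^{-1/6}a^{-2}\,da\,db\le C\omega.$$

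*Case* 2. $y<0$ and $O_m$ fails. Then $Y^->Y^+$. By independence the probability is at most $C\omega(\ell\,\mathbb P(O_m^c)+1)$.

*Case* 3. $y<-1/\omega$ and $O_m$ holds. Here $Z_1<Z_2$, $Z_1\le m$, $Z_2\ge-m$ and $Z_1Z_2>-1$. These inequalities force $\min_l|Z_l|\le m$. Since also $|Z_1-Z_2|>1$, Lemma 5.1(i) bounds the probability by $Cm\omega$.

What remains is the event $O_m\cap\{0<Y^--Y^+\le1/\omega\}$. It is contained in $\{Z\in S_-\}$, because $|Z_1-Z_2|\le1$ implies $Z_1Z_2\ge-\frac14$. On this event $Z$ is bounded, and $\log^+\eta-\log^+Y^-$ is bounded, by constants depending on $m$. Now (5.5) follows from (5.7) and independence, on letting $m\to\infty$ after $\omega\to0$.

Finally, $q$ has density $y^2\check f$ with respect to the law of $Z$, and $\omega y^2\check f\le C$. By Lemma 5.1(iii), $\omega y^2\check f\to2N$ uniformly where $z$ is bounded and $\omega^{-\delta}\le-y\le\omega^{\delta-1}$, for any fixed $\delta>0$. We have just shown that such regions carry all but an arbitrarily small fraction of $\mathbb P(Z\in S_-)$. This gives (5.6) for $S_-$. The case of $S_+$ follows by symmetry. □

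**6. Pairs of eigenfunctions.** For solutions $\psi_1,\psi_2$ at energies $E_1,E_2$, write

$$Z=\Big(\frac{\psi_1'}{\psi_1},\frac{\psi_2'}{\psi_2}\Big),\qquad W=\frac{\psi_1'\psi_2-\psi_1\psi_2'}{\omega}=y(Z)\,\psi_1\psi_2,\qquad R=|\vec\psi_1||\vec\psi_2|.$$

Then $W'=\psi_1\psi_2$ and $\eta(Z)=|W|/R$. Also $s(Z)$ is the sign of $W\,\vec\psi_1\cdot\vec\psi_2$. Under $\mathbb E$, the $\psi_l$ are the solutions which decay at $-\infty$. By Theorem 2.1, $Z(x)$ then has density $f$.

Let $F$ be a function of the noise and the two solutions on an interval $[x_0,x_1]$. Suppose that $F$ is multiplied by $c_1^2c_2^2$ when each $\psi_l$ is multiplied by $c_l$. Define

$$\mathbf Q(F)=\mathbb E\bigg[\frac{F\,\check f(Z(x_1))}{(\psi_1\psi_2)(x_1)^2}\bigg].\tag{6.1}$$

Given the noise, the map $Z(x_0)\mapsto Z(x_1)$ has Jacobian $(\psi_1\psi_2)(x_0)^2/(\psi_1\psi_2)(x_1)^2$. Changing variables turns (6.1) into its mirror image: the solutions decaying at $+\infty$, whose logarithmic derivatives have density $\check f$, are weighted by $f(Z(x_0))/(\psi_1\psi_2)(x_0)^2$. The first form does not depend on $x_0$, and the second does not depend on $x_1$. So $\mathbf Q$ does not depend on the interval. It is positive, and invariant under translation and reflection.

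We have $\mathbf Q(a(Z(0))W(0)^2)=\int a\,dq$. If $G\ge0$ is a function on $[x_0,x_1]$ which is unchanged by rescaling the solutions, then Lemma 5.1(i) gives

$$\mathbf Q\big(W(x_1)^2G\big)\le C\omega^{-1}\,\mathbb E\,G.\tag{6.2}$$

Below, $\|\cdot\|$ is the norm of $L^2(\mathbb R^2)$, and we abbreviate $a(Z(x))W(x)$ to $(aW)(x)$. By Lemma 5.1(i),

$$\|ayf\|^2\le C\omega^{-1}\,\mathbb E\,a(Z)^2.\tag{6.3}$$

LEMMA 6.1. *For $r\ge0$, $\ \mathbf Q\big(|(aW)(0)\,(bW)(r)|\big)\le Ce^{-cr}\,\|ayf\|\,\|by\check f\|$.*

PROOF. Define $(U_lh)(z)=|\psi_l(0)/\psi_l(r)|\,h(Z_l(r))$, where $\psi_l$ is the solution with $Z_l(0)=z$. The left-hand side equals

$$\big\langle|ayf|,\ \mathbb E[U_1\otimes U_2]\,|by\check f|\big\rangle .$$

Each $U_l$ is unitary on $L^2(\mathbb R)$ and preserves positivity. The Cauchy–Schwarz inequality in the second variable gives $\|\mathbb E[U_1\otimes U_2]\|\le\|\mathbb EU_1\|$. (This is a case of Herz's majorization principle.)

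In the angular coordinate, $U_1h(\theta)=|\Phi v_\theta|^{-1}h(\theta')$. Here $\Phi=\Phi_{E_1}(r)$, $v_\theta$ is the unit vector in direction $\theta$, and $\theta'$ is the direction of $\Phi v_\theta$. Since $d\theta'=|\Phi v_\theta|^{-2}d\theta$, we obtain

$$\langle\tilde h,\mathbb EU_1h\rangle^2\le\int\tilde h(\theta)^2\,\mathbb E|\Phi v_\theta|^{-p}\,d\theta\ \int h(\theta')^2\,\mathbb E|\Phi^{-1}v_{\theta'}|^{-p}\,d\theta'.$$

Now apply (2.1). □

For bounded functions $a,b$ we can therefore define

$$I(a,b)=\int_0^\infty\mathbf Q\big((aW)(0)\,(bW)(r)\big)\,dr.$$

PROPOSITION 6.2. *On $\{E_1<E_2\}$, the measure $\mathcal D$ has density $D=2I(1,1)$.*

Formulas of this kind appear in the physics literature [12, 15]. We give a proof by spectral averaging. The region $\{E_1>E_2\}$ is treated in the same way.

PROOF. Let $h$ be continuous with compact support in $\{E_1<E_2\}$. Let $F$ be $W(-r)W(0)$ or its absolute value, and let $F_{jk}$ be its value on $(\varphi_j,\varphi_k)$. We first show that

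$$\mathbb E\sum_{j,k}h(E_j,E_k)F_{jk}=\iint h(E_1,E_2)\,\mathbf Q(F)\,dE_1\,dE_2.\tag{6.4}$$

Let $H_\alpha=H+\alpha\delta_0$. Let $Z_E^+$ be the logarithmic derivative at 0 of the solution decaying at $+\infty$, and put $\alpha(E)=Z_E^+-Z_E(0)$. By stationarity, almost surely no eigenfunction of $H$ vanishes at 0, so $\delta_0$ is cyclic. Also, both decaying solutions exist for almost every $E$. The spectral averaging theorem [3, 19] then says that $H_\alpha$ has pure point spectrum for almost every $\alpha$, and that for $u\ge0$,

$$\int d\alpha\sum_{(E,\varphi)}\varphi(0)^2\,u(E,\alpha)=\int u(E,\alpha(E))\,dE.$$

The sum is over the normalized eigenpairs of $H_\alpha$.

Let $X(\alpha_1,\alpha_2)$ be the sum in (6.4), with $\varphi_j$ taken from $H_{\alpha_1}$ and $\varphi_k$ from $H_{\alpha_2}$. Derivatives at 0 are taken from the left. Let $\kappa$ be a smooth probability density supported near the origin of $\mathbb R^2$. We apply spectral averaging twice, and integrate out the noise on $(0,\infty)$. This gives

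$$\mathbb E\int\kappa X\,d\alpha=\iint h\ \mathbb E\bigg[\frac{F\,\check f_\kappa(Z(0))}{(\psi_1\psi_2)(0)^2}\bigg]dE_1\,dE_2,\qquad\check f_\kappa(z)=\int\kappa(\alpha)\check f(z+\alpha)\,d\alpha .$$

Let $\kappa$ shrink to a point mass. By Lemma 5.1(i), $\check f$ and $y\check f$ lie in $L^2$, so $y\check f_\kappa\to y\check f$ in $L^2$. The norms are bounded on the support of $h$. By the operator bound in the proof of Lemma 6.1, the right-hand side tends to that of (6.4).

For the left-hand side, let $m_\alpha$ put mass $|\vec\varphi(0-)|^2$ at the energy and direction of each eigenfunction of $H_\alpha$. Then $X$ is the integral against $m_{\alpha_1}\otimes m_{\alpha_2}$ of a continuous function with compact support, whose supremum has all moments. The second moments of $m_\alpha$ in the direction variable form the $2\times2$ spectral matrix of $H_\alpha$. Its Stieltjes transform is

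$$\frac1{Z_E-Z_E^++\alpha}\begin{pmatrix}1&Z_E\\Z_E&Z_E^2\end{pmatrix}-\begin{pmatrix}0&1/2\\1/2&Z_E\end{pmatrix},\qquad Z_E=Z_E(0),$$

which is continuous in $\alpha$. At $\alpha=0$ the spectral matrix is a sum of atoms of rank one, and so it determines $m_0$. Hence $m_\alpha\to m_0$ vaguely as $\alpha\to0$.

Taking $E=i$, we see that the mass of $m_\alpha$ on a compact set is at most

$$C\,\frac{1+|Z_i|^2}{|\operatorname{Im}Z_i|}=C\,\frac{|\vec\psi_i(0)|^2}{\int_{-\infty}^0|\psi_i|^2}.$$

This is bounded by a function of the noise on $[-1,0]$ which has all moments. Dominated convergence now gives (6.4).

For a pair of distinct eigenfunctions, $W_{jk}(x)=\int_{-\infty}^x\varphi_j\varphi_k$ and $\langle\varphi_j,x\varphi_k\rangle=-\int W_{jk}$. The function

$$K(a,b)=\mathbb E\sum_{j,k}h(E_j,E_k)\,\varphi_j(a)^2\,W_{jk}(b)\int W_{jk}$$

depends only on $b-a$. So $\int K(0,b)\,db=\int K(a,0)\,da$, which says that

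$$\int h\,d\mathcal D=\int_{\mathbb R}\mathbb E\sum_{j,k}h(E_j,E_k)\,W_{jk}(0)W_{jk}(r)\,dr.$$

The same computation with absolute values is finite, by (6.4) and Lemma 6.1. This justifies the interchanges, and (6.4) completes the proof. □

**7. Low-frequency asymptotics.** Mott's picture suggests that $W$ is nearly constant between the two wells, while $\log\eta$ rises at rate $2\gamma$ on $S_+$ and then falls at the same rate on $S_-$. The next proposition is a precise version of this.

PROPOSITION 7.1. *Uniformly over functions $b$ with $|b|\le1$,*

$$2\gamma\,I(s,b)=\int b\,\log^+\eta\,dq+o(\ell^2).$$

PROOF OF THEOREM 2.2. Write $I_{+-}$ for $I(\mathbf 1_{S_+},\mathbf 1_{S_-})$, and similarly for the other signs. By reflection, $I_{--}=I_{++}$. By Lemma 6.1, (6.3) and (5.5),

$$|I_{-+}|\le C\|\mathbf 1_{S_-}yf\|\,\|\mathbf 1_{S_+}y\check f\|=C\|\mathbf 1_{S_-}yf\|^2\le C\ell .$$

By (5.6), $\int_{S_\pm}\log^+\eta\,dq=(2N^2+o(1))\ell^2$. Apply Proposition 7.1 with $b=\mathbf 1_{S_+}$ and with $b=\mathbf 1_{S_-}$. This gives

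$$I_{++}-I_{-+}\sim N^2\ell^2/\gamma,\qquad I_{+-}-I_{--}\sim N^2\ell^2/\gamma .$$

Adding up the four terms, $I(1,1)\sim4N^2\ell^2/\gamma$. So $D\sim8N^2\ell^2/\gamma$, and this equals $n^2\ell^2/(2\gamma^3)$ because $n=4\gamma N$. □

It remains to prove Proposition 7.1. Fix $\varepsilon\in(0,\frac12)$ and $T\ge1$. Below, $C$ does not depend on $\varepsilon$ or $T$, while $o(1)$ refers to the limit with both fixed. Put

$$K=\omega^{-\varepsilon},\qquad\Lambda=\log^+(\eta/K),\qquad a=s\,\mathbf 1_{\{\eta>K\}},$$

and define

$$V(x)=(\Lambda W)(x+T)-(\Lambda W)(x)-2\gamma\int_x^{x+T}(aW)(x')\,dx'.$$

Let $\delta_T^2=T^{-2}\sup_{|v|=1}\mathbb E(\log|\Phi_E(T)v|-\gamma T)^2$. By (2.1), $\delta_T\to0$ as $T\to\infty$.

LEMMA 7.2. $\ \mathbf Q(V(0)^2)\le C(\delta_T^2+\varepsilon+o(1))\,T^2\ell$.

PROOF. Let $M\geq1$ be the largest norm of a transfer matrix between two points of $[0,T]$, at either energy. It has all moments, it is independent of $Z(0)$, and $\mathbb E(\log M)^2\le CT^2$ by submultiplicativity. For $x,x'\in[0,T]$,

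$$R(x)\le M^2R(x'),\qquad|W(x)-W(x')|\le TM^2R(x').\tag{7.1}$$

First consider the event $\{M>K^{1/10}\}$. For each $x\in[0,T]$, this event implies that the analogue of $M$ for $[0,x]$ or for $[x,T]$ exceeds $K^{1/20}$. By (6.2) and its reflection, $\mathbf Q(W(x)^2;M>K^{1/10})$ is smaller than any power of $\omega$. Since $\Lambda\le\ell$, the event contributes $o(1)$.

Now suppose that $M\le K^{1/10}$. We may assume that $\eta>K$ somewhere on $[0,T]$, since otherwise $V(0)=0$. Then (7.1) gives $W(x)=W(T)(1+O(TK^{-4/5}))$ throughout $[0,T]$. Therefore

$$\frac{V(0)}{W(T)}=\Lambda(Z(T))-\Lambda(Z(0))-2\gamma\int_0^Ta(Z(x))\,dx+o(1),\tag{7.2}$$

and $\log\eta(Z(x))-\log\eta(Z(0))=-\log(R(x)/R(0))+o(1)$. In particular (7.2) is bounded in absolute value by $\Xi=2\log M+2\gamma T+1$. There are three cases.

*Case* 1. $s(Z(x))$ is not constant on $[0,T]$. As $W$ does not vanish, $\vec\psi_1\cdot\vec\psi_2=0$ at some point, and there $\eta=1/\omega$. So $\eta(Z(0))\ge1/(2M^2\omega)$. By (6.2) and (5.4), the contribution is at most $C\,\mathbb E[\Xi^2M^2]$, which is $o(\ell)$.

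*Case* 2. $s(Z(x))=-1$ on $[0,T]$. By (6.2) and (5.5), the part where $\eta(Z(0))\le K^2$ contributes at most

$$C\omega^{-1}\,\mathbb P(Z\in S_-,\ \eta\le K^2)\,\mathbb E\,\Xi^2\le C(\varepsilon+o(1))T^2\ell.$$

If instead $\eta(Z(0))>K^2$, then $\eta>K$ throughout $[0,T]$, and (7.2) equals

$$2\gamma T-\log\big(R(T)/R(0)\big)+o(1).$$

Given $Z(0)$, this has mean square at most $4\delta_T^2T^2+o(1)$, by continuity of $\Phi_E(T)$ in $E$. Since $\mathbb P(Z\in S_-)\le C\omega\ell$, the contribution is at most $C(\delta_T^2+o(1))T^2\ell$.

*Case* 3. $s(Z(x))=+1$ on $[0,T]$. The reflection $x\mapsto T-x$ changes the signs of $W$ and $s$, and preserves $\mathbf Q$, $M$ and $V(0)$. So this reduces to Case 2. □

PROOF OF PROPOSITION 7.1. By Lemma 6.1 and (6.3), for any bounded $a'$,

$$\big|\mathbf Q\big((a'W)(-r)\,(bW)(0)\big)\big|\le C\omega^{-1}e^{-cr}\sup|a'|.\tag{7.3}$$

So we can sum the translates of $V$ and telescope:

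$$\sum_{k\ge1}\mathbf Q\big(V(-kT)\,(bW)(0)\big)=\int b\Lambda\,dq-2\gamma\,I(a,b).\tag{7.4}$$

By (7.3), the terms with $kT>2\ell/c$ contribute $o(1)$. There are at most $2\ell/(cT)$ other terms. We bound each of them by the Cauchy–Schwarz inequality, using Lemma 7.2 and $\mathbf Q(W(0)^2)=q(\mathbb R^2)\le C\ell$. Hence (7.4) is at most

$$C(\delta_T+\sqrt\varepsilon+o(1))\,\ell^2$$

in absolute value.

It remains to remove the cutoff $K$. By (5.6), $q(\eta\le K)\le C(\varepsilon+o(1))\ell$. Using the Cauchy–Schwarz inequality for $r\le2\ell/c$, and (7.3) for larger $r$, we get

$$|I(s-a,b)|\le C(\sqrt\varepsilon+o(1))\,\ell^2.$$

Also $0\le\log^+\eta-\Lambda\le\varepsilon\ell$, so replacing $\Lambda$ by $\log^+\eta$ changes (7.4) by at most $C\varepsilon\ell^2$. Altogether,

$$\limsup\ \ell^{-2}\,\Big|2\gamma I(s,b)-\int b\log^+\eta\,dq\Big|\le C(\delta_T+\sqrt\varepsilon).$$

Letting $T\to\infty$ and $\varepsilon\to0$ completes the proof of Proposition 7.1, and hence of Theorem 2.2 and (1.2). □
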